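\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,algorithmic,algorithm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{invariant}{Invariant}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Texp}{\operatorname{Texp}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Ex}{\operatorname{Exit}}

\title{Carving, Shields, and Races:\\ Optimal Strong-Diameter Padded Decomposition\\ for Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

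\maketitle

\begin{abstract}
We show that every weighted $K_r$-minor-free graph has a random partition into clusters of \emph{strong} diameter at most $\Delta$, in which each ball of radius $\gamma\Delta$ stays in one cluster with probability $r^{-O(\gamma)}$, for all $\gamma$ up to a universal constant. This padding parameter, $O(\log r)$, is optimal. The best previous strong-diameter bound was $O(r)$, due to Filtser. Conroy and Filtser obtained $O(\log r)$ for weak diameter, and left the strong-diameter case open, even for graphs of treewidth $r$.

The proof starts from ball carving with untruncated exponential radii. Some of the balls come out too large, but we show that they rarely reach far beyond any separator that is fixed in advance. This lets us break them up while losing only a constant factor in the padding.
\end{abstract}

\section{Introduction}

This paper studies random partitions of minor-free graphs into clusters of small diameter, under which any given small ball is likely to remain in one piece. The diameter of a cluster can be measured in two ways. A \emph{weak} bound lets two vertices of a cluster reach each other through the whole graph. A \emph{strong} bound asks for a short path inside the cluster. The second guarantee is the one needed when each cluster must carry its own spanning tree, as in routing and in spanner constructions, and it has been considerably harder to obtain.

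For graphs excluding $K_r$ as a minor, the weak-diameter problem is now settled. Abraham, Gavoille, Gupta, Neiman and Talwar~\cite{AGGNT19} achieved padding parameter $O(r)$, and Conroy and Filtser~\cite{CF25} reduced this to the optimal $O(\log r)$. For strong diameter the gap between the upper and lower bounds has remained exponential. Here we close it.

Let us fix the terminology. Let $G=(V,E)$ be an undirected graph with positive edge lengths and shortest-path metric $d_G$, and write $B_G(z,\rho)=\{v\in V\mid d_G(z,v)\le\rho\}$. A set $C\subseteq V$ has \emph{weak diameter} $\max_{u,v\in C}d_G(u,v)$ and \emph{strong diameter} $\max_{u,v\in C}d_{G[C]}(u,v)$. For a partition $P$ of $V$, we write $P(z)$ for the cluster of $z$.

\begin{definition}[Padded partitions]
A random partition $P$ of $V$ is \emph{$(\beta,\delta)$-padded with strong diameter $\Delta$} if its clusters always have strong diameter at most $\Delta$, and for all $z\in V$ and $0\le\gamma\le\delta$,
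\[
\Pr[B_G(z,\gamma\Delta)\subseteq P(z)]\ge e^{-\beta\gamma}~.
\]
A \emph{$(\beta,\delta)$-padded strong-diameter partition scheme} provides such a partition for every $\Delta>0$. The scheme is \emph{$\beta$-padded} if $\delta$ is a universal constant, and \emph{efficient} if sampling takes polynomial time. Weak-diameter schemes are defined analogously.
\end{definition}

We prove the following theorem.

\begin{theorem}\label{thm:main}
Every $K_r$-minor-free graph has an efficient $O(\log r)$-padded strong-diameter partition scheme.
\end{theorem}

The bound cannot be improved. Graphs on $r-1$ vertices exclude $K_r$, and some of them require padding parameter $\Omega(\log r)$ even for weak diameter~\cite{Bar96}.

Klein, Plotkin and Rao~\cite{KPR93} gave the first weak-diameter bound, $O(r^3)$. It was lowered to $O(r^2)$ by Fakcharoenphol and Talwar~\cite{FT03}, and then to $O(r)$ and $O(\log r)$ in the two papers mentioned above. For strong diameter, Abraham, Gavoille, Malkhi and Wieder~\cite{AGMW10} obtained a bound exponential in $r$ for cutting edges. An $(O(r^2),\Omega(1/r^2))$-padded scheme appears in~\cite{AGGNT19}, and Filtser~\cite{Fil19} improved it to $(O(r),\Omega(1/r))$. Conroy and Filtser~\cite{CF25} pose the improvement of this last bound as an open question, and point out that nothing better was known even for bounded treewidth. Theorem~\ref{thm:main} improves Filtser's padding parameter exponentially, and it extends the guarantee from radius $\Omega(\Delta/r)$ to radius $\Omega(\Delta)$. It also implies the padded decomposition theorem of~\cite{CF25}, which our proof does not use.

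Graphs of treewidth $k$ exclude $K_{k+2}$, and graphs of Euler genus $g$ exclude a clique on $O(\sqrt g)$ vertices. We therefore get the following.

\begin{corollary}\label{cor:list}
Let $G$ be a weighted graph, and let $k,g\ge2$.
\begin{enumerate}
\item If $G$ is $K_r$-minor-free, then it has a random partition of strong diameter at most $\Delta$ that cuts each edge of length $\ell$ with probability $O(\ell\log r/\Delta)$.
\item If $G$ has treewidth $k$, then it has an efficient $O(\log k)$-padded strong-diameter scheme.
\item If $G$ has Euler genus $g$, then it has an efficient $O(\log g)$-padded strong-diameter scheme.
\end{enumerate}
\end{corollary}

For the second item, the earlier strong-diameter bounds were $O(k)$ and $O(\log k+\log\log|V|)$~\cite{AGGNT19}, while $O(\log k)$ was known for weak diameter~\cite{FFIKLMZ25}. The bound in the third item is from~\cite{AGGNT19}; the only novelty there is that our algorithm does not need to be given an embedding.

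\subsection{Discussion of Techniques}

The usual way to build a padded partition is to grow balls with truncated exponential radii. The padding parameter is then logarithmic in the number of \emph{threateners} of a vertex $z$, that is, the centers whose balls could reach $z$. The process of~\cite{AGGNT19} has $2^{O(r)}$ threateners in expectation. Conroy and Filtser bring the number down to a polynomial by passing through a sparse cover, but their clusters need not be connected. We take another route, outlined informally below. Throughout, lengths are scaled so that the target diameter is $\Theta(t)$, where $t=\Theta(\log r)$.

\paragraph{Carving Without Truncation.}
We first fix an order of the vertices, using a cop-decomposition~\cite{Andreae86,AGGNT19}. Once a prefix of this order is deleted, the neighbors of each remaining component lie on fewer than $r^2$ paths, and each of these is a shortest path in a suitable subgraph. Following this order, we carve balls, called \emph{cells}, whose radii are exponential with mean $1$. Since nothing is truncated, a ball of radius $\rho$ survives with probability at least $e^{-2\rho}$, however many threateners it has. The difficulty is that the cell containing $z$ may have radius far larger than $t$.

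\paragraph{Bounding the Overshoot at a Separator.}
Define the \emph{depth} of a vertex to be the radius that its cell had left upon reaching it. Arbitrarily many centers may try to reach a fixed path. But those that succeed take disjoint parts of it, and there are few of them in expectation. Each success overshoots by an exponential amount. So with high probability, no vertex on a fixed family of $\mathrm{poly}(r)$ paths of length $\mathrm{poly}(r)$ has depth $t$. We apply this to the separator that surrounds a given ball. It follows that even when the ball lands in a huge cell, a small separator locally \emph{shields} it from the deep part of that cell.

\paragraph{From Shields to Few Threateners.}
Call a vertex \emph{exposed} if it has no shield. Deep vertices are exposed, so every vertex of a large cell is within distance $O(t)$ of an exposed one. Yet any fixed vertex is very unlikely to be in a thin neighborhood of the exposed set. We can thus afford to partition this neighborhood with a known scheme whose padding parameter is polynomial in $r$. The resulting clusters then \emph{race} for the rest of the cell, in the manner of Miller, Peng and Xu~\cite{MPX13}, which keeps them connected.

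It remains to see why only $\mathrm{poly}(r)$ clusters compete for $z$. Consider the earliest shield of $z$ in the order. Nearby vertices behind it are shielded too. The vertices of the separator itself are exposed, as a shield for one of them would be an earlier shield for $z$. So every competing cluster has to own a vertex of this separator, and few clusters do.

\paragraph{Choosing the Range of the Shields.}
A shield is valid only up to some distance, and the last argument loses $O(t)$ of this range. We therefore consider a nested sequence of exposed sets, one for each of $\mathrm{poly}(r)$ ranges, and pick one at random. The distance from a vertex to these sets is monotone and at most $O(t)$, so it seldom changes noticeably from one set to the next. The vertices where it does change are set aside and handled by the known scheme.

\subsection{Other Related Work}

Several of our ingredients are borrowed. Ball carving with exponential radii goes back to Bartal~\cite{Bar96}. The full version of~\cite{Fil19} already uses untruncated radii in minor-free graphs, and recurses on the regions that come out too large; that analysis needs rate $\Omega(r)$. Our vertex order is the cop-decomposition of Andreae~\cite{Andreae86} and~\cite{AGGNT19} with no buffers. The property we need from it (Lemma~\ref{lem:order}) is a weighted form of the bound of van den Heuvel et al.~\cite{HOQRS17} on strong coloring numbers. The analysis of the race with truncated head starts (Lemma~\ref{lem:race}) follows Filtser~\cite{Fil19}, and the idea of bounding threateners only in expectation is from~\cite{AGGNT19}. Looking at the earliest part of a cop-decomposition that meets a given ball is a step in the sparse covers of~\cite{Fil24,CF25}. The new ingredients are the overshoot bound for fixed separators, the shields, and their use in splitting large cells.

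The covers of~\cite{Fil24,CF25} are built on the buffered cop-decomposition of Chang et al.~\cite{CCLMST24}, which we do not need. For general graphs, Chang and Ghaffari~\cite{CG21} convert weak-diameter clusterings into strong-diameter ones, at a cost polylogarithmic in $|V|$.

\subsection{Organization of the Paper}

Section~\ref{sec:pre} sets up notation and states the one result that we use as a black box. Section~\ref{sec:tools} analyzes carving and racing in arbitrary graphs. Section~\ref{sec:order} constructs the vertex order, and Section~\ref{sec:strong} proves Theorem~\ref{thm:main}.

\section{Definitions and Notation}\label{sec:pre}

\paragraph{Graphs.}
All graphs are finite, and subgraphs inherit edge lengths. The length of a path or walk is the sum of its edge lengths, and vertices in different components are at distance $\infty$. Two disjoint vertex sets are \emph{adjacent} if an edge joins them. A graph is \emph{$K_r$-minor-free} if it does not contain $r$ disjoint connected vertex sets that are pairwise adjacent. This property passes to subgraphs. A partition \emph{cuts} a set if the set meets more than one of its parts.

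A $K_r$-minor-free graph also excludes all larger cliques. So we assume throughout that $r$ exceeds a sufficiently large universal constant, and we set
\[
t:=30\ln r~.
\]

\paragraph{Exponential Distributions.}
A variable $R\sim\Exp$ satisfies $\Pr[R\ge a]=e^{-a}$ for $a\ge0$. The truncated distribution $\Texp_{[0,t]}$ has density $e^{-y}/(1-e^{-t})$ on $[0,t]$.

\paragraph{The Base Partition.}
We rely on the following result.

\begin{theorem}[Filtser~\cite{Fil19}]\label{thm:base}
There is a universal constant $c_0$ such that every $K_r$-minor-free graph has an efficient $(c_0r,1/(c_0r))$-padded strong-diameter partition scheme.
\end{theorem}

For a $K_r$-minor-free graph $J$, let $\texttt{Base}(J)$ be a sample from this scheme with strong diameter $t$, taken on each component of $J$. A ball of radius $\rho$ is cut with probability at most $c_0r\rho/t$; when $\rho>t/(c_0r)$ this holds trivially. As $t\ge c_0$, for all $z\in V(J)$ and $\rho\ge0$,
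\begin{equation}\label{eq:base}
\Pr[\texttt{Base}(J)\text{ cuts }B_J(z,\rho)]\le r\rho~.
\end{equation}
In particular, an edge of length $\ell$ is cut with probability at most $r\ell$.

\section{Analysis}\label{sec:tools}

Our algorithm is built from two random processes. The first creates cells that may be too large, and the second is used to divide them. In this section we analyze both, with no assumption on excluded minors.

\begin{definition}[Carving Process]\label{def:carve}
Let $G$ have vertex set $\{1,\dots,n\}$, and put $G_1=G$. In round $j$, as long as $G_j$ is non-empty, let the \emph{center} $c_j$ be the smallest vertex of $G_j$, and draw $R_j\sim\Exp$ independently. The ball $B_{G_j}(c_j,R_j)$ becomes a \emph{cell}, and is deleted from $G_j$ to form $G_{j+1}$. A vertex $v$ of this cell has \emph{depth}
\[
\phi(v):=R_j-d_{G_j}(c_j,v)\ge0~.
\]
\end{definition}

The center of a cell is its smallest vertex. A shortest path in $G_j$ from $v$ to $c_j$ stays in the cell, and along it the depth grows by exactly the distance traveled. We call it a \emph{radial path} of $v$.

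\begin{definition}[Racing Process]\label{def:race}
Let $J$ be a graph. We are given finitely many \emph{contestants} $A$, each with a function $d_A:V(J)\to[0,\infty]$ such that $d_A(u)\le d_A(v)+d_J(u,v)$ for all $u,v$. One of them is the \emph{dummy} $\bot$, with $d_\bot\equiv3t$. Each contestant independently draws a head start $h_A\sim\Texp_{[0,t]}$. A vertex $v$ is \emph{won} by the contestant with the largest score $h_A-d_A(v)$, where ties are broken by a fixed order.
\end{definition}

The score of the dummy always lies in $[-3t,-2t]$. Hence for every vertex $v$,
\begin{align}
&\text{if $A$ wins $v$, then $d_A(v)\le4t$;}\label{eq:win}\\
&\text{if $d_A(v)<2t$ for some $A$, then $\bot$ does not win $v$.}\label{eq:dummy}
\end{align}

\subsection{Analysis of the Carving Process: Bounding the Depth Along a Path}

\begin{lemma}\label{lem:carve}
The carving process has the following properties.
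\begin{enumerate}
\item A fixed non-empty set $B$ of strong diameter at most $b$ lies in a single cell with probability at least $e^{-b}$. In particular, an edge of length $\ell$ is cut with probability at most $\ell$.
\item For a fixed path $Q$ of length $\ell$ and any $a\ge0$, the probability that some vertex of $Q$ has depth at least $a$ is at most $(1+\ell)e^{-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, condition on a history of the rounds before $j$ in which no cell has met $B$, and let $d=d_{G_j}(c_j,B)$. The $j$-th cell meets $B$ exactly when $R_j\ge d$. Since $G[B]$ is a subgraph of $G_j$, the cell contains $B$ whenever $R_j\ge d+b$. Thus
\[
\Pr[\text{cell $j$ contains $B$}]\ge e^{-b}\cdot\Pr[\text{cell $j$ is the first to meet $B$}]~,
\]
and we sum over $j$.

For the second item, condition on any history of the rounds before $j$. Let $d$ be the distance in $G_j$ from $c_j$ to the remaining vertices of $Q$, possibly $\infty$. The $j$-th cell meets $Q$ exactly when $R_j\ge d$, and it gives depth at least $a$ to a vertex of $Q$ exactly when $R_j\ge d+a$. By a union bound over $j$, the probability in question is at most
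\[
e^{-a}\sum_j\Pr[\text{cell $j$ meets $Q$}]=e^{-a}\cdot\E[\text{number of cells meeting $Q$}]~.
\]
The number of cells meeting $Q$ is at most one more than the number of cut edges of $Q$. By the first item its expectation is at most $1+\ell$.
\end{proof}

\subsection{Analysis of the Racing Process: Bounding the Probability of a Split}

\begin{lemma}\label{lem:race}
Let $z\in V(J)$ and $0\le\rho\le t$, and let $\cN=\{A\mid d_A(z)\le5t\}$, which includes the dummy. The probability that the vertices of $B_J(z,\rho)$ have more than one winner is at most
\[
(1-e^{-2\rho})\left(1+\frac{|\cN|}{e^t-1}\right)~.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:win}, only members of $\cN$ can win a vertex of the ball, so assume $|\cN|\ge2$. Their scores anywhere in the ball differ by at most $\rho$ from their scores at $z$. So the ball has a single winner unless some $A\in\cN$ \emph{leads narrowly}, meaning that its score at $z$ exceeds the best other score in $\cN$ by an amount in $[0,2\rho]$.

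Fix $A\in\cN$ and condition on the other head starts. There is then a number $a$ such that $A$ has the strictly largest score at $z$ in $\cN$ iff $h_A>a$, and leads narrowly iff $a\le h_A\le a+2\rho$. If $a>t$ the latter is impossible. Otherwise, with $b=\max\{a,0\}$,
\[
\Pr[a\le h_A\le a+2\rho]\le\frac{e^{-b}(1-e^{-2\rho})}{1-e^{-t}}
=(1-e^{-2\rho})\left(\Pr[h_A>a]+\frac1{e^t-1}\right)~.
\]
Remove the conditioning and sum over $A\in\cN$. At most one contestant has the strictly largest score, so the terms $\Pr[h_A>a]$ contribute at most $1$ in total.
\end{proof}

\section{A Vertex Order with Few Exits}\label{sec:order}

In this section we choose the order in which the carving process examines the vertices. Suppose that the vertices of $G$ are numbered $1,\dots,n$, and identify each vertex with its number.

\begin{definition}[Exits]
Let $J$ be a subgraph of $G$, let $i\ge0$ be an integer, and let $w>i$ be a vertex of $J$. Consider the walks in $J$ of length at most $\ell$ that start at $w$, and in which every vertex except possibly the last is larger than $i$. The last vertices of these walks that are larger than $i$ form the set $\In^J_i(w,\ell)$. Those that are at most $i$ form the set $\Ex^J_i(w,\ell)$.
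\end{definition}

\begin{lemma}\label{lem:order}
Given a $K_r$-minor-free graph $G$, one can in polynomial time number its vertices and partition them into paths, called \emph{branches}, so that the following holds. For all $i\ge0$, $w>i$ and $\ell\ge0$, the set $\Ex^G_i(w,\ell)$ is covered by fewer than $r^2$ subpaths of branches, each of length at most $2\ell$.
\end{lemma}

The construction is that of~\cite{Andreae86,AGGNT19,HOQRS17}, and we include it for completeness. We delete trees $T_1,T_2,\dots$ from $G$ until no vertex is left. In step $j$, take a component $C_j$ of the remaining graph, and a shortest-path tree of $G[C_j]$ with an arbitrary root. For each earlier tree adjacent to $C_j$, mark one of its neighbors in $C_j$. Then $T_j$ consists of the root and the tree paths from the root to the marked vertices. We number the vertices of $T_1$ first, then those of $T_2$, and so on.

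\begin{invariant}\label{inv:clique}
At all times, the deleted trees adjacent to any one component of the remaining graph are pairwise adjacent.
\end{invariant}

\begin{proof}
Step $j$ affects only the component $C_j$. A tree adjacent to a component of $G[C_j]\setminus T_j$ is either $T_j$ or an earlier tree adjacent to $C_j$. These earlier trees are pairwise adjacent by induction, and each is adjacent to $T_j$ by the choice of the marked vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
By Invariant~\ref{inv:clique}, $T_j$ and the earlier trees adjacent to $C_j$ are pairwise adjacent. Hence there are at most $r-2$ such earlier trees, and $T_j$ is a union of at most $r-2$ paths starting at its root. Go over these paths in turn, and let the part of each that has not been used yet be a branch. This partitions the vertices of $T_j$ into at most $r-2$ shortest paths of $G[C_j]$.

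Now let $D$ be the component of $w$ in $G[\{i+1,\dots,n\}]$, and let $T_j$ be the first tree that meets $D$. Then $D\subseteq C_j$. A vertex of $\Ex^G_i(w,\ell)$ has a neighbor in $D$ and is smaller than all vertices of $D$. So it lies in a tree $T_k$ that is either $T_j$ or an earlier tree adjacent to $C_j$. These trees have at most $(r-1)(r-2)<r^2$ branches altogether.

For each such $k$ we have $C_j\subseteq C_k$, because $C_j\cup T_k$ is connected and is still present at the start of step $k$. Therefore any two vertices of $\Ex^G_i(w,\ell)$ on the same branch of $T_k$ are joined, through $w$, by a walk in $G[C_k]$ of length at most $2\ell$. The branch is a shortest path of $G[C_k]$, so its subpath between the first and last such vertex has length at most $2\ell$.
\end{proof}

\section{An Optimal Strong-Diameter Partition}\label{sec:strong}

We now prove Theorem~\ref{thm:main}. Scale the edge lengths so that $\Delta=9t$, and delete all edges longer than $t$. The deletion does not change any ball of radius at most $t$, and restoring the edges can only decrease strong diameters. We keep the name $G$ for the resulting graph. Besides $t=30\ln r$, we use the parameters
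\[
\theta=r^{-3},\qquad M=r^{14},\qquad L=r^{15},\qquad s=r^{26}~.
\]
We have made no attempt to optimize constants.

\subsection{The Algorithm}

Number the vertices according to Lemma~\ref{lem:order}. Split every branch into \emph{segments}, by grouping its vertices according to $\lfloor p/\theta\rfloor$, where $p$ is the distance along the branch from one of its ends. Then run the carving process. A \emph{fragment} is a maximal subpath of a segment that lies in one cell. Thus the fragments partition $V$ into paths of length less than $\theta$.

A vertex $v$ is \emph{deep} if $\phi(v)\ge t$. A cell is \emph{large} if its center is deep, and \emph{small} otherwise. Small cells go directly to the output. Let $H$ be the disjoint union of the graphs $G[C]$ over all large cells $C$, so that $H$ has no edges between different cells.

\begin{definition}[Shields]\label{def:shield}
An integer $i$ with $0\le i<w$ is an \emph{$\ell$-shield} for a vertex $w$ of $H$ if
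\begin{itemize}
\item $\In^H_i(w,\ell)$ contains no deep vertex, and
\item $\Ex^H_i(w,\ell)$ meets at most $s$ fragments.
\end{itemize}
For an integer $k\ge1$, the \emph{exposed set} $X_k$ consists of the vertices of $H$ that have no $12kt$-shield. We write $f_k(v)=d_H(v,X_k)$.
\end{definition}

The algorithm picks an index $m\in\{1,\dots,M\}$ and a threshold $\tau\in[3\theta,4\theta]$, uniformly and independently. It divides $V(H)$ into three disjoint sets:
\begin{equation}\label{eq:sets}
U=\{v\mid f_m(v)\le\tau\},\qquad
Y=\{v\mid f_m(v)-f_{m+1}(v)>\tau\},\qquad
F=V(H)\setminus(U\cup Y)~.
\end{equation}
It partitions $U$ by the base scheme, and the clusters that meet $X_m$ become the \emph{sources}. The sources and the dummy race for the vertices of $F$, where a source $A$ uses the function $d_A(v)=d_{H[F\cup A]}(v,A)$. These functions satisfy Definition~\ref{def:race} with $J=H[F]$. Whatever is left at the end is again given to the base scheme. Algorithm~\ref{alg:main} lists the steps, each of which uses fresh randomness.

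\begin{algorithm}[ht]
\caption{\texttt{Shielded-Partition}($G$,$r$)}\label{alg:main}
\begin{algorithmic}[1]
\STATE Number the vertices by Lemma~\ref{lem:order}, and run the carving process.
\STATE Let $P$ be the set of small cells, and let $H$ be the disjoint union of the large cells.
\STATE Draw $m\in\{1,\dots,M\}$ uniformly, and compute $X_m$ and $X_{m+1}$.
\STATE Draw $\tau\in[3\theta,4\theta]$ uniformly, and define $U,Y,F$ by \eqref{eq:sets}.
\STATE Let $P_U\leftarrow\texttt{Base}(H[U])$. The sources are the clusters of $P_U$ that meet $X_m$.
\STATE Run the racing process on $H[F]$ with the sources and the dummy.
\STATE For each source $A$, add to $P$ the cluster formed by $A$ and the vertices it wins.
\STATE Add the other clusters of $P_U$ to $P$.
\STATE Let $W$ be the union of $Y$ and the vertices won by the dummy.
\STATE Add the clusters of $P_W\leftarrow\texttt{Base}(H[W])$ to $P$.
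\RETURN $P$.
\end{algorithmic}
\end{algorithm}

\subsection{The Analysis}

\begin{claim}\label{clm:diam}
The algorithm runs in polynomial time, and returns a partition of $V$ whose clusters have strong diameter at most $9t$.
\end{claim}

\begin{proof}
One shortest-path computation decides whether a given $i$ is an $\ell$-shield for a given $w$. So $X_m$ and $X_{m+1}$ can be found in polynomial time, and the other steps are clearly efficient. Every vertex is placed in exactly one cluster. Small cells have strong diameter at most $2t$, and the clusters of $P_U$ and $P_W$ have strong diameter at most $t$.

Suppose that a source $A$ wins $v$. By \eqref{eq:win}, a shortest path from $v$ to $A$ in $H[F\cup A]$ has length at most $4t$. Let $u\in F$ lie on this path, at distance $\ell$ from $v$ along it. From $v$ to $u$ the score of $A$ increases by exactly $\ell$, while any other score increases by at most $\ell$. So $A$ wins $u$ as well, and the whole path lies in the cluster of $A$. This cluster thus has strong diameter at most $4t+t+4t$.
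\end{proof}

We next record some elementary facts about shields.

\begin{proposition}\label{prop:shield}
For every outcome of the random choices:
\begin{enumerate}
\item If $i$ is an $\ell$-shield for $w$, and $v\in\In^H_i(w,\ell')$ with $0\le\ell'\le\ell$, then $i$ is an $(\ell-\ell')$-shield for $v$.
\item For all $k\ge1$ and $v\in V(H)$, we have $X_k\subseteq X_{k+1}$ and $0\le f_{k+1}(v)\le f_k(v)<2t$.
\item The sets $F$ and $X_{m+1}$ are disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
Concatenating walks gives $\In^H_i(v,\ell-\ell')\subseteq\In^H_i(w,\ell)$ and $\Ex^H_i(v,\ell-\ell')\subseteq\Ex^H_i(w,\ell)$, which proves the first item.

Taking $v=w$ shows that a shield stays valid when its range is reduced, so $X_k\subseteq X_{k+1}$. A deep vertex has no shield, and hence lies in every $X_k$. If $v\in V(H)$ is not deep, follow its radial path, which ends at a deep center. The vertices on it that are not deep are at distance less than $t$ from $v$, and edges have length at most $t$. So the first deep vertex is at distance less than $2t$.

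Finally, if $f_{m+1}(v)=0$, then $v\in U$ when $f_m(v)\le\tau$, and $v\in Y$ otherwise.
\end{proof}

We refer to the outcome of the carving process together with the index $m$ as the \emph{configuration}. It determines $H$, the fragments, $X_m$ and $X_{m+1}$. The next lemma bounds the expected number of threateners in the race, and it holds for every configuration. For $z\in V(H)$, let $N_z$ be the number of sources $A$ with $d_A(z)\le5t$ if $z\in F$, and let $N_z=0$ otherwise.

\begin{lemma}\label{lem:threat}
For every configuration and every $z\in V(H)$, we have $\E[N_z]\le3s$, where the expectation is over $\tau$ and $P_U$.
\end{lemma}

\begin{proof}
If $z\in X_{m+1}$ then $z\notin F$ and $N_z=0$. Otherwise $z$ has a $(12m+12)t$-shield, which is also a $(12m+6)t$-shield. Let $i$ be the \emph{smallest} $(12m+6)t$-shield for $z$, and put $Z=\Ex^H_i(z,6t)$. The set $Z$ depends only on the configuration, and it meets at most $s$ fragments. By Proposition~\ref{prop:shield}(1),
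\begin{equation}\label{eq:inside}
\In^H_i(z,6t)\cap X_m=\emptyset~.
\end{equation}

We claim that $Z\subseteq X_{m+1}$. If not, some $y\in Z$ has a $(12m+12)t$-shield $i'$, and $i'<y\le i$. All vertices on the walk witnessing $y\in Z$ are larger than $i'$. Reversing this walk gives $z\in\In^H_{i'}(y,6t)$. By Proposition~\ref{prop:shield}(1), $i'$ is then a $(12m+6)t$-shield for $z$, contrary to the choice of $i$.

Now let $A$ be a source counted by $N_z$. It meets $X_m$ and has diameter at most $t$ in $H[A]$. So $H[F\cup A]$ contains a walk of length at most $6t$ from $z$ to $X_m$. By \eqref{eq:inside}, some vertex of this walk is at most $i$, and the first such vertex $y$ belongs to $Z$. Since $y\in X_{m+1}$, it is not in $F$, and hence $y\in A$. Thus every source counted by $N_z$ meets one of the at most $s$ fragments that meet $Z$.

Fix one such fragment $Q$; it is a path in $H$ of length less than $\theta$. Call an edge of $Q$ \emph{broken} if exactly one of its ends is in $U$, or if its ends are in two different clusters of $P_U$. The number of clusters of $P_U$ meeting $Q$ is at most one more than the number of broken edges. Consider an edge of length $\ell$. The values of $f_m$ at its ends differ by at most $\ell$, so the first case has probability at most $\ell/\theta$. By \eqref{eq:base}, the second has probability at most $r\ell$. So in expectation at most $1+1+r\theta\le3$ clusters meet $Q$.
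\end{proof}

For the rest of the section, fix $z\in V$ and $0\le\rho\le\frac14\ln r$, and let $B_z=B_G(z,\rho)$. A configuration is \emph{safe} if $B_z$ lies in a single cell, and either that cell is small or
\begin{equation}\label{eq:safe}
f_m(w)>4\theta\quad\text{and}\quad f_m(w)-f_{m+1}(w)\le3\theta\qquad\text{for all }w\in B_z~.
\end{equation}
Note that \eqref{eq:safe} forces $B_z\subseteq F$ for every value of $\tau$.

\begin{lemma}\label{lem:safe}
The configuration is safe with probability at least $e^{-2\rho}(1-9\theta)$.
\end{lemma}

\begin{proof}
Let $B^+=B_G(z,\rho+4\theta)$, let $x$ be its smallest vertex, and put $i=x-1$. Write $Z(\ell)=\Ex^G_i(z,\ell)$. These objects are defined in $G$, and do not depend on any random choice. Nor do the subpaths, fewer than $r^2$ in number and of length at most $2\ell$, that cover $Z(\ell)$ by Lemma~\ref{lem:order}.

Each of these subpaths meets at most $2+2\ell/\theta$ segments. By Lemma~\ref{lem:carve}(1), the carving cuts at most $2\ell$ of its edges in expectation, and each cut edge adds at most one fragment. So for $\ell\ge1$,
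\begin{equation}\label{eq:frag}
\E[\text{number of fragments meeting }Z(\ell)]\le r^2(2+2\ell/\theta+2\ell)\le3r^5\ell~.
\end{equation}
Define the following bad events:
\begin{align*}
\cE_1&=\{\phi(x)\ge t\text{, or }\phi(y)\ge t+j-1\text{ for some integer }j\ge1\text{ and some }y\in Z(L+j)\},\\
\cE_2&=\{Z(L)\text{ meets more than $s$ fragments}\},\\
\cE_3&=\{f_m(y)-f_{m+1}(y)>3\theta\text{ for some }y\in Z(3t)\cap V(H)\}.
\end{align*}

\begin{claim}\label{clm:bad}
$\Pr[\cE_1\cup\cE_2\cup\cE_3]\le r^{-4}$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:carve}(2) to the one-vertex path $x$, and to the subpaths covering $Z(L+j)$ for each $j$. This gives
\[
\Pr[\cE_1]\le\sum_{j\ge1}r^2\bigl(1+2(L+j)\bigr)e^{-(t+j-1)}
\le5r^2Le^{-t}\sum_{j\ge1}je^{1-j}\le13r^{-13}~.
\]
By \eqref{eq:frag} and Markov's inequality, $\Pr[\cE_2]\le3r^5L/s=3r^{-6}$.

For $\cE_3$, fix the outcome of the carving, a fragment $Q$ in $H$, and a vertex $q\in Q$. By Proposition~\ref{prop:shield}(2), the differences $f_k(q)-f_{k+1}(q)$ for $k=1,\dots,M$ are nonnegative and sum to less than $2t$. So $f_m(q)-f_{m+1}(q)>\theta$ with probability at most $2t/(\theta M)$. When this does not occur, every $y\in Q$ has $f_m(y)-f_{m+1}(y)\le3\theta$, because $d_H(y,q)\le\theta$. Take a union bound over the fragments of $H$ that meet $Z(3t)$, and then the expectation over the carving. By \eqref{eq:frag},
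\[
\Pr[\cE_3]\le9r^5t\cdot\frac{2t}{\theta M}=18t^2r^{-6}~.
\]
The three bounds add up to at most $r^{-4}$, as $r$ is large.
\end{proof}

\begin{claim}\label{clm:good}
If $B^+$ lies in a single cell and none of $\cE_1,\cE_2,\cE_3$ occurs, then the configuration is safe.
\end{claim}

\begin{proof}
We may assume that the cell is large. It contains $x$, so its center $c$ satisfies $c\le x$.

We first show that $i$ is an $L$-shield for $z$. Since $\Ex^H_i(z,L)\subseteq Z(L)$ and $\cE_2$ fails, the condition on fragments holds. Suppose that some $v\in\In^H_i(z,L)$ is deep. This vertex is in the cell of $z$, so its radial path ends at $c$. Let $y$ be the first vertex on that path with $y\le x$, and let $d\ge0$ be the length of the path from $v$ to $y$. Then $\phi(y)\ge t+d$. If $y=x$, then $\cE_1$ occurs. Otherwise $y\le i$, and the walk from $z$ through $v$ to $y$ shows that $y\in Z(L+d)$. Again $\cE_1$ occurs, with $j=\lfloor d\rfloor+1$. So there is no such $v$, and $i$ is an $L$-shield.

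Since $L-3t\ge12(M+1)t$, Proposition~\ref{prop:shield}(1) now yields
\begin{equation}\label{eq:clear}
\In^H_i(z,3t)\cap X_{m+1}=\emptyset~.
\end{equation}
Shortest paths of $G$ from $z$ to vertices of $B^+$ stay in $B^+$, and $\rho+4\theta\le t$. Hence $B^+\subseteq\In^H_i(z,t)$.

Let $w\in B_z$. The ball $B_H(w,4\theta)$ is contained in $B^+$, so by \eqref{eq:clear} it avoids $X_{m+1}\supseteq X_m$. This gives $f_m(w)>4\theta$. Next, take a shortest path in $H$ from $w$ to $X_{m+1}$. Its length is less than $2t$, so by \eqref{eq:clear} it has a vertex that is at most $i$. The first such vertex $y$ lies in $Z(3t)$. We have $f_{m+1}(w)=d_H(w,y)+f_{m+1}(y)$ and $f_m(w)\le d_H(w,y)+f_m(y)$. As $\cE_3$ fails,
\[
f_m(w)-f_{m+1}(w)\le f_m(y)-f_{m+1}(y)\le3\theta~.\qedhere
\]
\end{proof}

The ball $B^+$ has strong diameter at most $2\rho+8\theta$. By Lemma~\ref{lem:carve}(1) and the two claims, the configuration is safe with probability at least $e^{-2\rho-8\theta}-r^{-4}$. Since $e^{-2\rho}\ge r^{-1/2}$, we have $r^{-4}\le\theta e^{-2\rho}$, and Lemma~\ref{lem:safe} follows.
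\end{proof}

It remains to account for the steps that come after the choice of the configuration.

\begin{lemma}\label{lem:cut}
Condition on a configuration in which $B_z$ lies in a single cell. Then $P$ cuts $B_z$ with probability at most $7\rho/\theta$. If the configuration is safe, then $P$ cuts $B_z$ with probability at most $1-e^{-3\rho}$.
\end{lemma}

\begin{proof}
If the cell is small, then $B_z$ is not cut. So assume that it is large. Shortest paths from $z$ to vertices of $B_z$ stay in $B_z$, and thus $B_z=B_{H[S]}(z,\rho)$ for every set $S$ with $B_z\subseteq S\subseteq V(H)$. If $P$ cuts $B_z$, then one of the following events occurs:
\begin{align*}
\cC_1&=\{B_z\text{ meets at least two of }U,Y,F\},\\
\cC_2&=\{B_z\subseteq U\text{ and $P_U$ cuts }B_z\},\\
\cC_3&=\{B_z\subseteq F\text{ and $B_z$ has more than one winner}\},\\
\cC_4&=\{B_z\subseteq W\text{ and $P_W$ cuts }B_z\}.
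\end{align*}
On $B_z$, the values of $f_m$ lie in an interval of length $2\rho$, and those of $f_m-f_{m+1}$ lie in an interval of length $4\rho$. The event $\cC_1$ requires $\tau$ to fall in one of them, so $\Pr[\cC_1]\le6\rho/\theta$. By \eqref{eq:base}, we have $\Pr[\cC_2]\le r\rho$ and $\Pr[\cC_4]\le r\rho\cdot\Pr[z\in W]$. For $\cC_3$, apply Lemma~\ref{lem:race} given $\tau$ and $P_U$, and then average using Lemma~\ref{lem:threat}:
\[
\Pr[\cC_3]\le(1-e^{-2\rho})\left(1+\frac{3s+1}{e^t-1}\right)
\le(1-e^{-2\rho})\left(1+\frac1r\right)\le1-e^{-2\rho}+\frac{2\rho}r~.
\]
The four bounds sum to at most $6\rho/\theta+2r\rho+4\rho\le7\rho/\theta$, which is the first assertion.

Now suppose that the configuration is safe. Then $B_z\subseteq F$, so $\cC_1$ and $\cC_2$ are impossible. We show that $\Pr[z\in W]\le4r\theta$. Fix $\tau$, and let $\pi$ be a shortest path in $H$ from $z$ to $X_m$, ending at $x'\in X_m$. Every vertex $v$ of $\pi$ satisfies
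\[
f_m(v)=f_m(z)-d_H(z,v)\qquad\text{and}\qquad f_{m+1}(v)\ge f_{m+1}(z)-d_H(z,v)~.
\]
Subtracting, and using $z\notin Y$, we see that $\pi$ avoids $Y$. As $f_m$ decreases along $\pi$, the path consists of a prefix in $F$ followed by a suffix in $U$ of length at most $\tau\le4\theta$. The suffix lies in $B_{H[U]}(x',4\theta)$. So by \eqref{eq:base}, with probability at least $1-4r\theta$ it is contained in one cluster $A$ of $P_U$. In that case $A$ is a source and $d_A(z)\le f_m(z)<2t$, and \eqref{eq:dummy} gives $z\notin W$.

It follows that $\Pr[\cC_4]\le4r^2\theta\rho=4\rho/r$. Therefore $B_z$ is not cut with probability at least
\[
e^{-2\rho}-\frac{6\rho}r\ge e^{-2\rho}\left(1-\frac{6\rho}{\sqrt r}\right)\ge e^{-2\rho-12\rho/\sqrt r}\ge e^{-3\rho}~.
\]
Here we used $e^{2\rho}\le\sqrt r$, and $1-a\ge e^{-2a}$ for $0\le a\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
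Claim~\ref{clm:diam} gives the running time and the strong diameter $9t=\Delta$. We show that $\Pr[B_z\subseteq P(z)]\ge e^{-100\rho}$ whenever $0\le\rho\le\frac14\ln r$.

If $\rho\ge\theta$, it is enough to count the safe configurations. By Lemmas~\ref{lem:safe} and~\ref{lem:cut},
\[
\Pr[B_z\subseteq P(z)]\ge e^{-2\rho}(1-9\theta)\cdot e^{-3\rho}\ge e^{-5\rho-10\theta}\ge e^{-15\rho}~.
\]

Now let $\rho<\theta$. By Lemma~\ref{lem:carve}(1), the carving cuts $B_z$ with probability at most $2\rho$. By Lemma~\ref{lem:safe}, the configuration is unsafe with probability at most $2\rho+9\theta\le11\theta$. Apply Lemma~\ref{lem:cut} separately to the safe configurations, and to the unsafe ones in which $B_z$ lies in one cell. This gives
\[
\Pr[P\text{ cuts }B_z]\le2\rho+3\rho+11\theta\cdot\frac{7\rho}\theta=82\rho\le1-e^{-100\rho}~,
\]
where the last step holds since $\rho<r^{-3}$.

Finally, put $\rho=\gamma\Delta=270\gamma\ln r$. We conclude that the partition is $(27000\ln r,\,1/1080)$-padded.
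\end{proof}

\section{Further Directions}

Taking independent samples from Theorem~\ref{thm:main} gives strong-diameter sparse covers with constant padding, but their overlap is $\mathrm{poly}(r)\cdot\log|V|$. Conroy and Filtser~\cite{CF25} ask for such covers with overlap $\mathrm{poly}(r)$, and for a general reduction from strong covers to strong padded partitions. We do not settle either question here. Also, our proof uses the excluded minor only through Lemma~\ref{lem:order} and the bound \eqref{eq:base}. It would be interesting to find other graph classes in which a polynomial padding bound can be made logarithmic in the same way.

\end{document}
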